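# The Korteweg–de Vries Flow on Arbitrary Semibounded Sturm–Liouville Operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Sturm–Liouville operator that is bounded from below can be written as a Krein string, and the Korteweg–de Vries (KdV) equation then becomes the Harry Dym equation. We prove that, after an explicit change of time, this equation extends uniquely to a continuous, global, isospectral flow on the space of *all* strings with the vague topology. No regularity, decay, growth, or periodicity is assumed. In particular, the result covers every potential in $H^{-1}_{\rm loc}(\mathbb R)$ whose Schrödinger operator is bounded from below. On strings made of point masses, the same flow is the Volterra lattice. The main step is an ordering theorem for entire transformations of Weyl–Titchmarsh functions of order two and minimal type.

## 1. Introduction

We ask on which Sturm–Liouville operators the KdV equation acts. Eckhardt, Gesztesy, Nichols, and Teschl [5] developed Weyl–Titchmarsh theory for the expressions
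$$\tau\psi=\frac1r\Big(-\big(p[\psi'+\vartheta\psi]\big)'+\vartheta p[\psi'+\vartheta\psi]+q\psi\Big),\qquad p^{-1},q,r,\vartheta\in L^1_{\rm loc},$$
which include all potentials in $H^{-1}_{\rm loc}$. They name the low regularity theory of KdV as one source of interest in such coefficients.

Suppose that $p>0$ and that the operator is bounded from below. After adding a constant, $\tau f=0$ has a positive solution $f(y)$. The substitution $dx=dy/(pf^2)$, $d\mu=f^2r\,dy$, $Y=\psi/f$ turns $\tau\psi=z\psi$ into the string equation
$$-Y''=zY\mu\quad\text{on an interval }(a,b)\ni0.\tag{1.1}$$
If $\tau=-d^2/dy^2+q$ and $q$ is a smooth solution of the KdV equation
$$2q_t=-q_{yyy}+6qq_y,\tag{1.2}$$
then the density $\rho$ of $\mu$ solves the Harry Dym equation
$$\rho_t=(\rho^{-1/2})_{xxx}.\tag{1.3}$$
This correspondence is classical [16], [20]. Equation (1.1) makes sense for every nonnegative Radon measure, but (1.3) does not. We show that the only obstruction is the time variable. Introduce the clock
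$$s(t)=\int_0^t\rho(0,t')^{-1/2}\,dt'.\tag{1.4}$$
Our principal result, Theorem 6.2, reads as follows.

*In the time $s$, equation (1.3) extends in exactly one way to a jointly continuous flow on the nonzero, nonnegative Radon measures on $(a,b)$ with the vague topology. The flow is global and preserves the spectrum, its type, and its multiplicity.*

On discrete strings this flow is the Volterra lattice (Theorem 7.1). Thus lattice solutions are limits of smooth KdV solutions. Conversely, lattice solutions converge to KdV solutions, in the time $s$, whenever the initial strings converge vaguely.

The change of time cannot be omitted (Remark 7.2). We do not claim that the original time $t$ converges along approximating sequences, nor that strings which come from potentials form an invariant set.

In the original time, KdV is well-posed in $H^{-1}$, by Kappeler and Topalov [10] on the circle and by Killip and Vişan [11] on the line. The exponent is sharp; see Molinet [17]. Grudsky and Rybkin [6] treat singular step-like data. Kotani [14] and Kong, Kotani, and Zhang [13] construct flows under conditions on the Weyl functions. Uniqueness of bounded solutions is due to Chapouto, Killip, and Vişan [2], and global well-posedness for smooth data with bounded derivatives appears in the recent preprint [23]. All of these results restrict the local regularity and the behavior at infinity. Continuum limits from the Toda lattice to KdV in Sobolev spaces were obtained by Koch and Liu [12].

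Remling [19] proposed constructing flows on general canonical systems from entire cocycles acting on Weyl functions. Hur and Ong [7] found obstructions to doing so under the usual assumptions of the KdV hierarchy. Theorem 6.2 supplies such a flow on the class of strings. Other isospectral deformations of strings with measure coefficients, of Camassa–Holm type, are studied in [3]. The connection between the Volterra lattice and discrete spectral problems goes back to Kac and van Moerbeke [8] and Moser [18].

Two ingredients of the proof are borrowed. The two entire functions in Lemma 5.1, which cannot both be large, are modeled on the proof of de Branges's ordering theorem [1, Theorem 35]. The conservation law for the reciprocal of the diagonal Green's function is central in [11]. In de Branges's setting, a growth bound forces one of the two functions to be trivial. In ours, both can be transcendental. We show that the regions where they are large then have a well-defined order, and that this order is stable under deformation.

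Section 2 collects facts about strings, and Section 3 introduces the transformations of Weyl functions that we use. Section 4 treats smooth solutions. The ordering theorem is proved in Section 5 and the flow is constructed in Section 6. Section 7 contains the applications to lattices and to distributional potentials.

We write $\Pi=\mathbb C\setminus[0,\infty)$ and $W(f,g)=fg'-f'g$. The area mean of $h$ over $|z|<R$ is $A_R[h]$. The letter $c$ denotes positive constants which may change from line to line.

## 2. The Basics on Krein Strings

The following setting is fixed throughout.

**Hypothesis 2.1.** Let $-\infty\le a<0<b\le\infty$. Let $\mathcal M$ be the set of nonnegative Radon measures on $(a,b)$, with the zero measure removed if $(a,b)=\mathbb R$. It carries the metrizable topology of convergence against $C_c((a,b))$.

Let $\mathcal C$ be the cone of functions
$$f(z)=\alpha-\beta z+\int_{(0,\infty)}\frac{-z}{\lambda-z}\,d\nu(\lambda),\qquad z\in\Pi,\tag{2.1}$$
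with $\alpha,\beta\ge0$, $\nu\ge0$, and $\int(1+\lambda)^{-1}d\nu<\infty$. These are the complete Bernstein functions of $-z$. We use the following facts from [21, Chs. 6, 7].

- The sets $\{f\in\mathcal C: f(-1)\le c\}$ are compact for locally uniform convergence in $\Pi$.
- As $R$ increases to $\infty$, $f(-R)$ is nondecreasing and $f(-R)/R$ decreases to $\beta$.
- If $f\not\equiv0$, then $1/f=\gamma+\int_{[0,\infty)}(\lambda-z)^{-1}d\sigma(\lambda)$ with $\gamma\ge0$ and $\sigma\ge0$. Moreover, $\theta-\pi\le\arg f(re^{i\theta})\le0$ for $0<\theta\le\pi$.

Put $k(z)=\sup_{\lambda\ge0}(1+\lambda)/|\lambda-z|$. Then $1\le k(z)\le1+(1+|z|)/|\operatorname{Im}z|$, and $k$ is bounded at infinity along each ray $\arg z=\theta\in(0,2\pi)$. The integral representations give
$$f(-1)/k(z)\le|f(z)|\le|z|\,k(z)f(-1),\qquad f\in\mathcal C.\tag{2.2}$$
Since $A_R[|\lambda-z|^{-1}]\le c/(\lambda+R)$, we also have, with absolute constants,
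$$A_R[|f|]\le cf(-R),\qquad A_R[\log k]\le c\quad(R\ge1).\tag{2.3}$$
For an entire function $E$, subharmonicity gives
$$\max_{|z|\le R}\log^+|E|\le4A_{2R}[\log^+|E|].\tag{2.4}$$
In particular, an entire function bounded by $ck$ on $\Pi$ is constant.

For $\mu\in\mathcal M$ and $z<0$, let $\psi_+$ and $\psi_-$ be positive solutions of (1.1) which are principal at $b$ and at $a$, respectively. Thus $\psi_+/\psi_-$ tends to $0$ at $b$ and to $\infty$ at $a$. Consequently, the nonnegative solutions form the cone spanned by $\psi_\pm$. Using left derivatives, define the Weyl functions $m_\pm=\mp\psi_\pm'(0)/\psi_\pm(0)$.

**Theorem 2.2** (Krein, Kasahara; see [4], [15]). *The map $\mu|_{[0,b)}\mapsto m_+$ is a homeomorphism from the nonnegative Radon measures on $[0,b)$, with the vague topology, onto $\{f\in\mathcal C: f(0-)=1/b\}$. The coefficient $\beta$ of $m_+$ is $\mu(\{0\})$.*

The analogous statement holds on $(a,0]$. An atom at $0$ can be divided between the two sides, so we call each of the pairs $(m_++\kappa z,\,m_--\kappa z)$, $0\le \kappa\le\mu(\{0\})$, a *Weyl pair* of $\mu$. Theorem 2.2 has three consequences.

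- Two functions in $\mathcal C$ with values $1/b$ and $1/|a|$ at $0-$, not both zero, form a Weyl pair of exactly one $\mu\in\mathcal M$.
- If Weyl pairs of $\mu_n$ converge to a Weyl pair of $\mu$, then $\mu_n\to\mu$.
- If $\mu_n\to\mu$ in $\mathcal M$, then any Weyl pairs of $\mu_n$ have a subsequence converging to a Weyl pair of $\mu$.

The reciprocal of the diagonal Green's function is
$$\omega(z,x;\mu)=\partial_x\log(\psi_-/\psi_+).$$
It belongs to $\mathcal C\setminus\{0\}$, with $\beta=\mu(\{x\})$. For fixed $x$ it is continuous in $\mu$ by the preceding remarks. For $z<0$, its reciprocal is $1$-Lipschitz in $x$. Hence $\omega$ is jointly continuous. We omit $x$ when $x=0$, so that $\omega=m_++m_-$ for every Weyl pair.

Finally, put $v_\pm=(1,\mp m_\pm)^\top$. The Weyl matrix
$$M=\frac{v_+v_-^\top+v_-v_+^\top}{2\omega}\tag{2.5}$$
is a matrix Herglotz function, as in [5, Sect. 10]. Its measure $\Omega$ is supported in $[0,\infty)$. It is the spectral matrix measure of the Friedrichs realization of (1.1).

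## 3. Entire Transformations of Weyl Functions

**Definition 3.1.** Let $\mu,\tilde\mu\in\mathcal M$, and let $\Theta=z(F_2-F_1)$ with $F_1,F_2\in\mathcal C$. A *link* from $\mu$ to $\tilde\mu$ with *exponent* $\Theta$ is a real entire $2\times2$ matrix function $T$ such that $T(0)=I$ and
$$Tv_\pm=(\omega/\tilde\omega)^{1/2}e^{\mp\Theta}\,\tilde v_\pm\quad\text{on }\Pi.\tag{3.1}$$
Here and below, square roots are positive for $z<0$.

A change of Weyl pair multiplies both vectors $v_\pm$ by $\begin{pmatrix}1&0\\-\kappa z&1\end{pmatrix}$. Hence the existence of a link with a given exponent does not depend on the pairs chosen. Solving (3.1) gives $\det T=1$, $TMT^\top=\tilde M$, and
$$T=\frac1{(\omega\tilde\omega)^{1/2}}\begin{pmatrix}m_-e^{-\Theta}+m_+e^{\Theta}&e^\Theta-e^{-\Theta}\\ \tilde m_-m_+e^\Theta-\tilde m_+m_-e^{-\Theta}&\tilde m_+e^{-\Theta}+\tilde m_-e^\Theta\end{pmatrix}.\tag{3.2}$$
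Links can be composed and inverted, and their exponents then add or change sign.

**Lemma 3.2.** *If a link has exponent $\Theta\equiv0$, then $\tilde\mu=\mu$.*

*Proof.* We have $T_{12}=0$. The entire function $T_{11}=(\omega/\tilde\omega)^{1/2}$ has nonnegative real part, so it equals $1$. Thus $T_{21}=\tilde m_--m_-=m_+-\tilde m_+$. This difference is entire and vanishes at $0$, so (2.1) shows that it is a multiple of $z$. The two pairs therefore differ only in how the atom at $0$ is divided. ∎

**Lemma 3.3.** (i) *There is an absolute constant $c_0$ such that every link with exponent $\pm zF$, $F\in\mathcal C$, satisfies*
$$\Big|\log\frac{\tilde\omega(-R)}{\omega(-R)}\Big|\le c_0\big(1+RF(-R)\big),\qquad R>0.$$

(ii) *Suppose that $\mu_n\to\mu$ in $\mathcal M$ and that $\mu_n$ is linked to $\tilde\mu_n$ with exponent $\pm zF_n$, where $F_n\in\mathcal C$ and $\sup_n F_n(-1)<\infty$. Then, along a subsequence, $\tilde\mu_n\to\tilde\mu\in\mathcal M$ and $F_n\to F$, and $\mu$ is linked to $\tilde\mu$ with exponent $\pm zF$.*

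*Proof.* (i) By (2.2) and (3.2),
$$|T_{11}|\le\big(\omega(-1)/\tilde\omega(-1)\big)^{1/2}|z|\,k^2e^{|\Theta|}.$$
The same bound holds for $T_{22}$ with the quotient inverted. Since $0=\log|T_{jj}(0)|\le A_1[\log|T_{jj}|]$, the case $R=1$ follows from (2.3). Replacing $z$ by $Rz$ gives the general case.

(ii) Pass to a subsequence along which the Weyl pairs of $\mu_n$ converge. By (i), $\tilde\omega_n(-1)$ is bounded above and away from zero. We may therefore assume that $\tilde m_{n,\pm}\to\tilde m_\pm$ and $F_n\to F$ in $\mathcal C$, with $\tilde m_++\tilde m_-\not\equiv0$.

By (3.2) and (2.2)–(2.4), the matrices $T_n$ are locally uniformly bounded in $\mathbb C$. Any subsequential limit satisfies $T(0)=I$ and (3.1). Letting $z\uparrow0$ in (3.1) gives $\tilde m_\pm(0-)=m_\pm(0-)$. Hence $(\tilde m_+,\tilde m_-)$ is a Weyl pair of some $\tilde\mu\in\mathcal M$, and $\tilde\mu_n\to\tilde\mu$. ∎

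**Definition 3.4.** A continuous curve $s\mapsto\mu_s\in\mathcal M$, defined on an interval containing $0$, is an *orbit* if the following two conditions hold.

(O1) For each $s$, there is a link from $\mu_0$ to $\mu_s$ with exponent $zF_s$, where
$$F_s(z)=\int_0^s\omega(z;\mu_\sigma)\,d\sigma.$$

(O2) $\mu_s(\{0\})=0$ for a.e. $s$.

Note that $\operatorname{sgn}(s)F_s\in\mathcal C$. By (O2) and dominated convergence,
$$F_s(-R)=o(R),\qquad R\to\infty.\tag{3.3}$$
If $\mu_s$ is an orbit, then so is $s\mapsto\mu_{s_0+s}$.

**Lemma 3.5.** *Let $K\subset\mathcal M$ be compact and let $L>0$. Then $|F_s(-1)|$ is bounded uniformly over all orbits with $\mu_0\in K$ and all $|s|\le L$ in their domains.*

*Proof.* Choose $R\in(0,1]$ with $e^{2c_0}LR\max_K\omega(-1)<1$. As long as $R|F_\sigma(-R)|\le1$, Lemma 3.3(i) gives $\omega(-R;\mu_\sigma)\le e^{2c_0}\omega(-1;\mu_0)$. Integrating and using continuity, we find that $R|F_s(-R)|<1$ for all $|s|\le L$. Therefore $|F_s(-1)|\le|F_s(-R)|/R\le R^{-2}$. ∎

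## 4. Classical Solutions

**Definition 4.1.** Let $J\ni0$ be an interval, let $\rho$ be a smooth positive solution of (1.3) on $(a,b)\times J$, and put $u=\rho^{-1/2}$. We call $\rho$ a *classical solution* if, for every $\kappa>0$, all solutions of $dx/dt=\kappa u(x,t)$ exist in $(a,b)$ throughout $J$. It is *complete* if $J=\mathbb R$ and the clock (1.4) maps $\mathbb R$ onto $\mathbb R$.

The condition on $u$ prevents signals from entering through the endpoints. For $(a,b)=\mathbb R$, it holds if $\rho\ge c(1+x^2)^{-1}$ locally uniformly in $t$.

**Lemma 4.2.** *Every classical solution, parametrized by $s$, is an orbit. Moreover,*
$$\partial_t\omega=2z\,\partial_x(u\omega),\qquad z<0.\tag{4.1}$$

*Proof.* Equation (1.3) is the compatibility condition of $Y_{xx}=-z\rho Y$ and
$$Y_t=z(2uY_x-u_xY).\tag{4.2}$$
Thus (4.2) maps the solutions of (1.1) at time $0$ linearly onto those at time $t$. In terms of $(Y,Y_x)^\top$ at $x=0$, this map is the matrix $T$ determined by
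$$T_t=z\begin{pmatrix}-u_x&2u\\-u_{xx}-2z\rho u&u_x\end{pmatrix}T,\qquad T|_{t=0}=I.\tag{4.3}$$
It is real entire, has determinant $1$, and equals $I$ at $z=0$.

Let $z<0$. Along the curves $dx/dt=-2zu$ we have $dY/dt=-zu_xY$. These curves exist throughout $J$, so the evolution maps the cone of nonnegative solutions onto the corresponding cone at time $t$. It therefore maps the extreme rays, spanned by $\psi_\pm$, to extreme rays. It does not interchange them, because it preserves the Wronskian.

We may thus let $\psi_\pm$ evolve by (4.2). This gives $\partial_t\log(\psi_-/\psi_+)=2zu\omega$, and hence (4.1). Furthermore, $Tv_\pm=c_\pm\tilde v_\pm$ with $c_\pm>0$, where
$$c_+c_-=\frac{\omega}{\tilde\omega},\qquad\log\frac{c_-}{c_+}=2z\int_0^tu\omega\big|_{x=0}\,dt'=2zF_s.$$
This is (3.1) for $z<0$, and it extends analytically to $\Pi$. Condition (O2) is trivial. ∎

**Lemma 4.3.** *Let $q$ be a smooth real solution of (1.2) on $\mathbb R\times J$, with $|q|\le c(1+|y|)$ locally uniformly in $t$. Let $f,\varphi$ be real solutions of the compatible system*
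$$\psi_{yy}=q\psi,\qquad\psi_t=q\psi_y-\tfrac12q_y\psi,$$
*such that $f>0$, $W(f,\varphi)=1$, and $\varphi(0)=0$ at $t=0$. Then $x=\varphi/f$ and $\rho=f^4$ define a classical solution on a fixed interval $(a,b)$. If $J=\mathbb R$ and $q$ is bounded on $\mathbb R^2$, this solution is complete.*

*Proof.* Put $D=\partial_t-q\partial_y$. Then $Df=-\frac12q_yf$ and $Dx=0$. The integral curves of $D$ exist throughout $J$. Hence $f$ stays positive, the range of $x$ is independent of $t$, and $D$ is the time derivative at fixed $x$. Since $x_y=f^{-2}=u$, we obtain
$$u_x=-2f_y/f,\qquad u_{xx}=2f_y^2-2qf^2,\qquad u_{xxx}=-2q_yf^4=D\rho.$$
The curves $dx/dt=\kappa u$ are the curves $dy/dt=\kappa-q$, which exist throughout $J$.

Now let $q$ be bounded, and put $H=-d^2/dy^2+q$. The substitution $Y=\psi/f$ shows that $u\,\omega(-1,x)$ is the reciprocal of the diagonal Green's function of $H+1$. We have $H\ge0$ because $f>0$. Together with the boundedness of $q$, this gives $H+1\ge c(-d^2/dy^2+1)$ uniformly in $t$. Hence $u\,\omega(-1,x)\ge c$ and $|F_{s(t)}(-1)|\ge c|t|$. By Lemma 3.5, $|s(t)|\to\infty$ as $|t|\to\infty$. ∎

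**Lemma 4.4.** *The initial values of complete classical solutions are dense in $\mathcal M$.*

*Proof.* Consider smooth positive densities for which $u$ equals the distance to the endpoint near each finite endpoint, and $u=|x|$ near each infinite one. They are dense in $\mathcal M$.

For such a density, $y=\int_0^x\rho^{1/2}$ ranges over $\mathbb R$. Put $f=\rho^{1/4}$, $\varphi=xf$, and $q=f_{yy}/f$. Then $q-\frac14\in C_c^\infty(\mathbb R)$. By the classical theory for Schwartz data and Galilean invariance, $q$ evolves to a smooth solution of (1.2) that is bounded on $\mathbb R^2$. Now apply Lemma 4.3. ∎

## 5. The Ordering Theorem

In this section we prove that an orbit is determined by its initial point. Given a link, put
$$G_\pm=(\omega\tilde\omega)^{-1/2}e^{\pm\Theta},\qquad\text{so that}\qquad G_+-G_-=T_{12}.$$

**Lemma 5.1.** *There are unique entire functions $P_\pm$ such that $P_\pm(-1)=0$ and $G_\pm-P_\pm=O(k)$ on $\Pi$. They are real, and*
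$$|G_\pm-P_\pm|\le ck,\qquad\min(|P_+|,|P_-|)\le ck,\tag{5.1}$$
$$\max_{|z|\le R}\log^+|P_\pm|\le c+cR\,(F_1+F_2)(-2R),\qquad R\ge1.\tag{5.2}$$
*The constant depends only on upper bounds for $|\Theta(-1)|$ and $1/(\omega\tilde\omega)(-1)$.*

*Proof.* Let $E=\begin{pmatrix}1&0\\T_{11}&T_{12}\end{pmatrix}$. By (2.5) and (3.1),
$$EME^\top=\begin{pmatrix}1/\omega&\frac12(G_++G_-)\\ \frac12(G_++G_-)&1/\tilde\omega\end{pmatrix}.$$
Since $E$ is real entire, this matrix differs from $\int_{[0,R]}(\lambda-z)^{-1}d\Sigma(\lambda)$ by a function analytic in $|z|<R$, where
$$d\Sigma=E\,d\Omega\,E^\top\ge0.$$
The diagonal entries of $\Sigma$ are therefore the measures representing $1/\omega$ and $1/\tilde\omega$. By the Cauchy–Schwarz inequality, the integral
$$C(z)=\int\frac{d\Sigma_{12}(\lambda)}{\lambda-z}$$
converges, and $|C|\le(\omega\tilde\omega)(-1)^{-1/2}k$.

The functions $\frac12(G_++G_-)-C$ and $G_+-G_-$ are entire, so $G_\pm-C$ are entire. Subtracting their values at $-1$ defines $P_\pm$ and gives the first bound in (5.1). The second follows from $\min|G_\pm|\le|\omega\tilde\omega|^{-1/2}$ and (2.2). Estimate (5.2) follows from $|P_\pm|\le cke^{|\Theta|}$, (2.3), and (2.4). Uniqueness follows from the remark after (2.4). ∎

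**Lemma 5.2.** *If $P_+$ or $P_-$ is a polynomial, then $\Theta\equiv0$.*

*Proof.* The product $G_+G_-=1/(\omega\tilde\omega)$ is bounded at infinity on every nonreal ray, and $P_\pm$ have finite order by (5.2). The Phragmén–Lindelöf theorem therefore gives the following statement.

$(*)$ If $|G_\mp|$ stays away from zero at infinity on every nonreal ray, then $P_\pm$ is constant.

In particular, if one of $P_\pm$ is a nonconstant polynomial, the other is constant. Inverting the link interchanges $P_+$ and $P_-$, so we may assume that $P_-$ is constant. Then $G_-=C+\gamma_0$ for a real constant $\gamma_0$.

Suppose $\gamma_0\ne0$. Since $C\to0$ along nonreal rays, $(*)$ shows that $P_+$ is constant too. Then $T_{12}=O(k)$, so $T_{12}\equiv T_{12}(0)=0$ and $\Theta\equiv0$.

Suppose $\gamma_0=0$. Then
$$\begin{pmatrix}1/\omega&G_-\\G_-&1/\tilde\omega\end{pmatrix}=\begin{pmatrix}\gamma&0\\0&\tilde\gamma\end{pmatrix}+\int\frac{d\Sigma(\lambda)}{\lambda-z}$$
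is nonnegative and nondecreasing for $z<0$. So is the minimum of its quadratic form over the vectors $(\xi,1)$, $\xi\in\mathbb R$. This minimum equals
$$\frac1{\tilde\omega}-\omega G_-^2=\frac{1-e^{-2\Theta}}{\tilde\omega}=T_{12}\,(T_{11}-T_{12}m_+).$$
The last expression tends to $0$ as $z\uparrow0$. Hence the minimum vanishes identically, and $\Theta\equiv0$. ∎

We next recall the Carleman–Tsuji inequality [22, Theorem III.68]. Let $h\ge0$ be continuous and subharmonic in $\mathbb C$, and put $B(r)=\max_{|z|=r}h$. If $h$ vanishes somewhere on $|z|=r$, let $\theta(r)$ be the angular measure of $\{h>0\}$ on this circle. Otherwise put $\theta(r)=\infty$. Then, with an absolute constant,
$$B(r_1)\le cB(r_2)\exp\Big(-\pi\int_{2r_1}^{r_2/2}\frac{dr}{r\theta(r)}\Big),\qquad0<4r_1<r_2.\tag{5.3}$$
If four nonzero such functions are positive on pairwise disjoint sets, then $\sum_j\pi/\theta_j(r)\ge8$ for large $r$. Thus $\prod_jB_j(r)\ge cr^8$, and *the four functions cannot all be $o(|z|^2)$*. This is the Denjoy–Carleman–Ahlfors argument.

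Let $\mathcal U$ be the set of pairs $(h_+,h_-)$ of nonzero, nonnegative, continuous subharmonic functions on $\mathbb C$ such that
$$h_\pm(\bar z)=h_\pm(z),\qquad h_+h_-=0,\qquad h_\pm=o(|z|^2).$$

**Lemma 5.3.** *There is a map $\varepsilon:\mathcal U\to\{1,-1\}$, continuous for locally uniform convergence, with the following property. If $h_\pm\to\infty$ along the rays $\arg z=\theta_\pm\in[0,\pi]$, then $\varepsilon(h_+,h_-)=\operatorname{sgn}(\theta_--\theta_+)$.*

*Proof.* Take $r$ so large that both functions have a positive maximum on $|z|=r$. Put $X=\{|z|\ge r,\ \operatorname{Im}z\ge0\}$. Call a point of the upper semicircle $|z|=r$ an *exit point* of $h\in\{h_+,h_-\}$ if it starts a path in $X\cap\{h>0\}$ along which $h\to\infty$.

*Step 1: every maximum point $z_0$ of $h$ on the semicircle is an exit point.* The function $h$ is not constant on $|z|\le r$, since it vanishes where the other function is positive. By the maximum principle, there are points arbitrarily near $z_0$ where $h>B(r)$. The set $\{h>B(r)\}$ lies in $|z|>r$.

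Moreover, $h$ is unbounded on each component of each set $\{h>K\}$. Otherwise $h-K$, extended by zero outside that component, would be a bounded nonconstant subharmonic function. Passing through nested components gives a path from $z_0$ along which $h\to\infty$. Reflecting its lower parts places it in $X$.

*Step 2: exit points do not alternate.* Suppose that $z_1,z_2,z_3$ have increasing arguments, that $z_1,z_3$ are exit points of one function $h$, and that $z_2$ is an exit point of the other function $h'$. Let $\gamma_1,\gamma_2,\gamma_3$ be corresponding paths, and put $K=\max_{|z|\le r}(h+h')$. The tails of $\gamma_1,\gamma_3$ lie in components of $\{h>K\}$. The tails of $\gamma_2$ and of its mirror image lie in components of $\{h'>K\}$. All of these components lie in $|z|>r$.

If the first two components coincided, reflection would give a path from $z_1$ to $z_3$ in $X\cap\{h>0\}$. Such a path must meet $\gamma_2$, which is impossible. If the last two coincided, there would be a path from $z_2$ to the real axis in $X\cap\{h'>0\}$. Such a path must meet $\gamma_1$ or $\gamma_3$, which is also impossible.

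The four components are therefore distinct. Restrict $h-K$ or $h'-K$ to each of them and extend by zero. This gives four subharmonic functions which are positive on disjoint sets and are $o(|z|^2)$, a contradiction.

*Step 3: the sign.* By Step 2, all exit points of $h_+$ lie on one side of all exit points of $h_-$. Put $\varepsilon=1$ if those of $h_+$ have the smaller arguments, and $\varepsilon=-1$ otherwise.

By Step 1, $\varepsilon$ can be read off from any maximum point of $h_+$ and any maximum point of $h_-$. These two points are distinct, and limits of maximum points are maximum points. Hence $\varepsilon$ is locally constant in $(h_+,h_-,r)$. In particular, it is independent of $r$. The assertion about rays follows by taking $r$ large. ∎

**Theorem 5.4.** *Two orbits with the same initial point coincide on their common domain.*

*Proof.* Denote the orbits by $\mu^j_s$ and their functions by $F^j_s$, $j=1,2$. We treat $s\ge0$. For $s\le0$ all exponents change sign, and the argument is the same. The functions $s\mapsto F^j_s(-1)$ are continuous and strictly increasing. Choose $S_1,S_2>0$ with
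$$F^1_{S_1}(-1)=F^2_{S_2}(-1).$$
We claim that $\mu^1_{S_1}=\mu^2_{S_2}$.

Let $\Gamma$ be the broken line from $(0,S_2)$ through $(S_1,S_2)$ to $(S_1,0)$. For $(s_1,s_2)\in\Gamma$, there is a link from $\mu^1_{s_1}$ to $\mu^2_{s_2}$ with exponent
$$\Theta=z\big(F^2_{s_2}-F^1_{s_1}\big).$$
Away from the corner of $\Gamma$, we have $\Theta(-1)\ne0$. Suppose the claim is false. By Lemma 3.2, $\Theta\not\equiv0$ at the corner as well. By Lemma 5.2, both $P_+$ and $P_-$ are then transcendental at every point of $\Gamma$.

The constants in Lemma 5.1 are uniform on $\Gamma$. By (3.3) and (5.2),
$$\log^+|P_\pm(z)|=o(|z|^2)\quad\text{uniformly on }\Gamma.\tag{5.4}$$
The functions $G_\pm$ depend continuously on $(s_1,s_2)$. By Montel's theorem and the uniqueness statement in Lemma 5.1, so do $P_\pm$.

We next extend the second bound in (5.1) to the real axis, in the form
$$\min(|P_+(z_0)|,|P_-(z_0)|)\le c|z_0|^9,\qquad|z_0|\ge2.\tag{5.5}$$
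By symmetry, assume $\operatorname{Im}z_0\ge0$. Put $R=|z_0|$ and $\delta=R^{-8}$. For $\delta\le r\le\frac12$, (5.1) gives $\min_\pm|P_\pm(z_0+ir)|\le K:=cR^9$. One of the two functions, say $P$, satisfies this bound on a set of $r$ of logarithmic measure at least $\frac12\log\frac1{2\delta}$. Apply (5.3) to $h(\zeta)=\log^+(|P(z_0+\zeta)|/K)$ with $r_1=\delta/2$ and $r_2=1$. Since $\theta(r)\le2\pi$ on that set, we get $h(0)\le cR^2\delta^{1/4}=c$. This proves (5.5).

Choose $c_1$ larger than the constant in (5.5), and such that $|P_\pm|\le c_1$ for $|z|\le2$ throughout $\Gamma$. Define
$$h_\pm(z)=\log^+\frac{|P_\pm(z)|}{c_1|z|^9}\quad(|z|\ge1),\qquad h_\pm(z)=0\quad(|z|\le1).$$
These functions are subharmonic, and they are nonzero because $P_\pm$ are transcendental. By (5.4) and (5.5), they define a continuous map $\Gamma\to\mathcal U$. Hence $\varepsilon(h_+,h_-)$ is constant on $\Gamma$.

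At $(0,S_2)$ we have $\Theta=zF$ with $F\in\mathcal C\setminus\{0\}$. On the negative axis, $\Theta\le-c|z|$ for large $|z|$. On the ray $\arg z=3\pi/8$, we have $-\pi/4\le\arg\Theta\le3\pi/8$, so (2.2) gives $\operatorname{Re}\Theta\ge c|z|$ for large $|z|$. On both rays, $|\omega\tilde\omega|^{-1/2}\ge c/|z|$ for large $|z|$. Thus $h_-\to\infty$ on the first ray and $h_+\to\infty$ on the second, which gives $\varepsilon=1$.

At $(S_1,0)$ the exponent has the form $-zF$ with $F\in\mathcal C\setminus\{0\}$, so $\varepsilon=-1$. This contradiction proves the claim.

The two orbits therefore agree when parametrized by $\xi=F_s(-1)$. Since $ds=d\xi/\omega(-1)$, their parameters $s$ agree as well. ∎

## 6. The Flow

**Lemma 6.1.** *Let $\mu^n_s$, $s\in\mathbb R$, be the orbits of complete classical solutions, and suppose that $\mu^n_0\to\mu\in\mathcal M$. Then $\mu^n_s$ converges, locally uniformly in $s$, to an orbit $\mu_s$ starting at $\mu$. Moreover, $\partial_s\mu_s=\partial_x^3U$ in the sense of distributions for a nonnegative Radon measure $U$ on $(a,b)\times\mathbb R$.*

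*Proof.* By Lemmas 3.5 and 3.3(ii), the set $\{\mu^n_s:n\in\mathbb N,\ |s|\le L\}$ is relatively compact in $\mathcal M$. In particular, $\omega(-1)$ is bounded on it.

Suppose that $s_j-s_j'\to0$ with $s_j,s_j'\in[-L,L]$, and that $\mu^{n_j}_{s_j}$ and $\mu^{n_j}_{s_j'}$ converge. The exponents linking them tend to zero, so the two limits coincide by Lemmas 3.3(ii) and 3.2. The curves are therefore equicontinuous. A subsequence converges locally uniformly to a continuous curve $\mu_s$, which satisfies (O1) by Lemma 3.3(ii).

To prove (O2), put $U_n(x,s)=u_n(x,t)/u_n(0,t)$, where $t$ corresponds to $s$ under the clock of the $n$th solution. Integrating (4.1) from $0$ to $x$ gives, for $z<0$,
$$\omega(z,x;\mu^n_s)\,U_n=\omega(z,0;\mu^n_s)+\frac1{2z}\,\partial_s\int_0^x\omega(z,x';\mu^n_s)\,dx'.\tag{6.1}$$
The functions $\omega(z,x;\mu^n_s)$ converge locally uniformly in $(x,s)$ to a positive continuous function. Testing (6.1) at $z=-1$ against nonnegative test functions shows that the measures $U_n\,dx\,ds$ are locally bounded. Let $U$ be a subsequential vague limit. Then (6.1) holds in the sense of distributions for $\mu_s$ and $U$. The equation $\partial_s\mu_s^n=\partial_x^3U_n$ passes to the limit as well.

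Divide the limiting form of (6.1) by $-z$ and let $z\to-\infty$. Since $\omega(z,x;\mu_s)/(-z)$ decreases to $\mu_s(\{x\})$, the last term disappears. We obtain
$$\mu_s(\{x\})\,dU(x,s)=\mu_s(\{0\})\,dx\,ds.$$
The left side is carried by the Borel set $\{(x,s):\mu_s(\{x\})>0\}$. For each $s$, this set contains only countably many $x$, so it has planar Lebesgue measure zero. The right side is absolutely continuous. Hence both sides vanish, which proves (O2).

Thus every subsequence has a further subsequence converging to an orbit through $\mu$. By Theorem 5.4, the whole sequence converges. ∎

**Theorem 6.2.** *Assume Hypothesis 2.1. There is a unique continuous map*
$$\mathbb R\times\mathcal M\ni(s,\mu)\mapsto S(s)\mu\in\mathcal M$$
*such that every classical solution of (1.3) satisfies*
$$\rho(\cdot,t)\,dx=S\Big(\int_0^t\rho(0,t')^{-1/2}dt'\Big)\big(\rho(\cdot,0)\,dx\big).\tag{6.2}$$
*It has the following properties.*

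(i) *$S(0)$ is the identity, and $S(s+s')=S(s)S(s')$.*

(ii) *For each $s$ and $\mu$, there is a real entire matrix function $T$ with $\det T=1$, $T(0)=I$, and $\log\|T(z)\|=o(|z|^2)$, such that the Weyl matrix and spectral measure of $S(s)\mu$ are*
$$M_s=TMT^\top,\qquad d\Omega_s=T\,d\Omega\,T^\top.$$
*In particular, the flow preserves the spectrum, its absolutely continuous, singular continuous, and point parts, and their multiplicities.*

(iii) *The curve $s\mapsto S(s)\mu$ is the only orbit on $\mathbb R$ starting at $\mu$.*

*Proof.* By Lemmas 4.4 and 6.1, every $\mu\in\mathcal M$ starts an orbit defined on $\mathbb R$. It is unique by Theorem 5.4, and we denote it by $S(s)\mu$. This gives (iii). Property (i) holds because shifted orbits are orbits. Identity (6.2) follows from Lemma 4.2 and Theorem 5.4.

For continuity, let $\mu_n\to\mu$. By Lemmas 4.4 and 6.1, there are initial values $\nu_n$ of complete classical solutions such that $S(s)\nu_n$ is within distance $1/n$ of $S(s)\mu_n$ for $|s|\le n$. Then $\nu_n\to\mu$, so Lemma 6.1 gives $S(s)\nu_n\to S(s)\mu$ locally uniformly in $s$. The same therefore holds for $S(s)\mu_n$. Uniqueness of a continuous map satisfying (6.2) follows from Lemma 4.4.

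For (ii), take the link in (O1). Its growth bound follows from (3.2), (3.3), and (2.2)–(2.4). Stieltjes inversion gives the formula for $\Omega_s$. Since $T$ is invertible on $\mathbb R$, the operators of multiplication by $\lambda$ in $L^2(d\Omega)$ and $L^2(d\Omega_s)$ are unitarily equivalent. ∎

As a by-product, we obtain uniqueness for smooth solutions without any bound on their derivatives.

**Corollary 6.3.** *A classical solution of (1.3) is determined by its initial value. The same is true of a smooth real solution of (1.2) with $|q|\le c(1+|y|)$ locally uniformly in $t$, provided that $-d^2/dy^2+q(\cdot,0)$ is bounded from below.*

*Proof.* By (6.2), the initial value determines $\rho$ as a function of $s$. It then determines $t$, since $dt=\rho(0,\cdot)^{1/2}ds$.

For (1.2), a Galilean transformation makes the initial operator positive, so Lemma 4.3 applies. The function $\rho$ determines $q=f_{yy}/f$ as a function of $(x,t)$, because $f=\rho^{1/4}$ and $\partial_y=u\,\partial_x$. Finally, $y(x,t)$ is determined by $\partial_ty=-q$. ∎

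## 7. The Volterra Lattice and Distributional Potentials

Let $(a,b)=\mathbb R$. Consider masses $w_j(t)>0$ at points $x_j(t)$, $j\in\mathbb Z$, with $\ell_j=x_{j+1}-x_j>0$, which evolve by
$$\dot x_j=-\frac2{w_j},\qquad\dot w_j=\frac2{\ell_{j-1}}-\frac2{\ell_j}.\tag{7.1}$$
The quantities $V_{2j}=1/(w_j\ell_j)$ and $V_{2j+1}=1/(\ell_jw_{j+1})$ then solve the Volterra lattice
$$\dot V_n=2V_n(V_{n+1}-V_{n-1}).$$
Put $u(x,t)=(x-x_j)(x_{j+1}-x)/\ell_j$ for $x_j\le x\le x_{j+1}$.

**Theorem 7.1.** *Suppose that (7.1) holds on an interval containing $0$, and that $x_j(t)\to\pm\infty$ as $j\to\pm\infty$ for each $t$. Then $\mu(t)=\sum_jw_j\delta_{x_j}$ satisfies*
$$\mu(t)=S\Big(\int_0^tu(0,t')\,dt'\Big)\mu(0).$$

*Proof.* The masses move strictly to the left, so only finitely many pass $x=0$ during a compact time interval. Hence the clock is strictly increasing and (O2) holds.

A solution of (1.1) is piecewise linear. Its values $Y_j=Y(x_j)$ and its slopes $p_j$ on $(x_j,x_{j+1})$ satisfy
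$$Y_{j+1}-Y_j=\ell_jp_j,\qquad p_j-p_{j-1}=-zw_jY_j.$$
Differentiating and using (7.1) shows that these relations are compatible with
$$\dot Y_j=-\frac{p_{j-1}+p_j}{w_j},\qquad\dot p_j=z\,\frac{Y_j+Y_{j+1}}{\ell_j}.$$
Between the masses, this evolution is exactly (4.2).

The associated matrix $T$ solves (4.3) with $\rho=0$ while no mass is at $x=0$. When $x_j$ passes $0$, it is multiplied by $\begin{pmatrix}1&0\\-zw_j&1\end{pmatrix}$. Thus $T$ is real entire, $\det T=1$, and $T(0)=I$.

The function $u$ is continuous and $1$-Lipschitz in $x$. For $z<0$, the curves $dx/dt=-2zu$ therefore exist on the whole time interval. They meet each mass at most once, and $Y$ is continuous at these crossings. The rest of the proof of Lemma 4.2 now applies and gives (O1). The assertion follows from Theorem 5.4. ∎

**Remark 7.2.** No jointly continuous extension of (1.3) to $\mathcal M$ exists in the original time. To see this, take a lattice solution as in Theorem 7.1, and a value $L>0$ of its clock with $S(L)\mu\ne\mu$. Approximate $\mu$ by initial values of complete classical solutions $\rho_n$. Let $t_n$ be the time at which the $n$th clock reaches $L$.

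The measures $S(s)\mu$, $0\le s\le L$, are singular. By Theorem 6.2 and the Cauchy–Schwarz inequality, $\int_0^1\rho_n^{1/2}dx\to0$ uniformly for $0\le t\le t_n$. Hence $\int_0^1u_n\,dx\to\infty$ uniformly on these intervals. On the other hand, (6.1) shows that
$$\int_0^{t_n}\!\!\int_0^1u_n\,dx\,dt=\int_0^L\!\!\int_0^1U_n\,dx\,ds$$
is bounded. Thus $t_n\to0$, although $\rho_n(\cdot,t_n)\,dx\to S(L)\mu\ne\mu$. In the limit, the lattice motion takes no KdV time.

Finally, we return to distributional potentials. Let $q\in H^{-1}_{\rm loc}(\mathbb R)$ be real with $-d^2/dy^2+q\ge1$. Any lower bound can be brought to this form by adding a constant. By [5, Sect. 11], both endpoints are limit-point, and $-\psi''+q\psi=0$ has unique positive solutions $\chi_\pm$ which are square integrable near $\pm\infty$ and satisfy $\chi_\pm(0)=1$. Put
$$f=\frac{\chi_++\chi_-}{\sqrt{2W(\chi_+,\chi_-)}},\qquad\varphi=\frac{\chi_--\chi_+}{\sqrt{2W(\chi_+,\chi_-)}}.$$
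Then $x=\varphi/f$ maps $\mathbb R$ onto $(-1,1)$. Let $\mu[q]$ be the image of $f^2dy$ under this map. Its density is $\rho=f^4$, so $\mu[q]$ determines $y=\int_0^x\rho^{1/2}$ and $q=f''/f$.

**Corollary 7.3.** *Let $q$ be as above, with no condition at infinity. There are smooth bounded solutions $q_n$ of (1.2) on $\mathbb R^2$ such that*
$$-d^2/dy^2+q_n(\cdot,0)\ge1,\qquad q_n(\cdot,0)\to q\ \text{ in }H^{-1}_{\rm loc}.$$
*For every such sequence, the strings obtained from $\mu[q_n(\cdot,0)]$ by Lemma 4.3, parametrized by $s$, converge to $S(s)\mu[q]$ locally uniformly in $s\in\mathbb R$.*

*Proof.* A positive solution at energy $1$ gives the Miura representation $q=1+\eta'+\eta^2$ with $\eta\in L^2_{\rm loc}$; see [9]. Approximating $\eta$ in $L^2_{\rm loc}$ by functions in $C_c^\infty$ gives initial values for the required $q_n$.

By Theorem 6.2, it remains to show that $\mu[q_n(\cdot,0)]\to\mu[q]$. Choose primitives of the potentials which converge in $L^2_{\rm loc}$. The coefficients of the first-order systems for a solution and its quasi-derivative [5, Sect. 2] then converge in $L^1_{\rm loc}$. Hence the fundamental matrices converge locally uniformly. The solutions $\chi_{n,+}$ are positive on both sides of $0$ and equal $1$ there, so their quasi-derivatives at $0$ are bounded.

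Let $\zeta$ be smooth, equal to $0$ for $y\le0$ and to $1$ for $y\ge1$. Apply the lower bound for the operator to $\zeta\chi_{n,+}$, with an additional cutoff that is removed at $+\infty$. This gives
$$\int\zeta^2\chi_{n,+}^2\,dy\le\int(\zeta')^2\chi_{n,+}^2\,dy\le c.$$
Every subsequential limit of $\chi_{n,+}$ is therefore square integrable near $+\infty$, and so equals $\chi_+$. The same argument applies to $\chi_{n,-}$. Thus $f_n\to f$ and $\varphi_n\to\varphi$ locally uniformly, and the measures converge vaguely on $(-1,1)$. ∎
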